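# Infinitely many families of irregular surfaces in ℙ⁴, and the irregularity on hypersurfaces of fixed degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Up to pull-back by finite self-maps of ℙ⁴, only finitely many families of smooth irregular surfaces in ℙ⁴ were known, all of degree at most 15. We construct infinitely many new ones, of general type and unbounded degree, on a single quintic hypersurface. We show that five is the least degree for which this can happen, by classifying the irregular surfaces on arbitrary quartics. We also prove the sharp bound $q\le1$ for surfaces of general type on arbitrary quintics. Finally, the irregularity is bounded on hypersurfaces of any fixed degree.

## 1. Introduction

We work over ℂ. For a smooth connected surface $X\subset\mathbb P^4$, let $H$ be the hyperplane class, $d$ the degree, $\pi$ the sectional genus and $q$ the irregularity. Let $m=m(X)$ be the least degree of a hypersurface containing $X$.

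Two long-standing problems are to find the irregular surfaces in ℙ⁴ and to bound their irregularity. The conjectured bound is $q\le 2$.

### Previous results

The known irregular surfaces are listed by Abo and Ranestad [AR]:

- elliptic quintic scrolls;
- elliptic conic bundles of degree 8 [ADS];
- abelian and bielliptic surfaces of degrees 10 and 15 (Horrocks–Mumford, Serrano and others; see [ADHPR]);
- the elliptic surfaces of degree 12 found in [AR];
- pull-backs of these by finite maps $\mathbb P^4\to\mathbb P^4$.

To my knowledge, nothing has been added to this list since 2002.

Surfaces not of general type form finitely many families [EP]. If $m\le3$, the only irregular surface is the elliptic quintic scroll; this goes back to Roth and Koelblen and is reproved in [NR]. For larger $m$, the best results I know are those of Naie and Reider [NR, Theorem 1.4]:

- If $m=4$, the Albanese dimension is at most one. If moreover the quartic has only ordinary double points, an irregular $X$ is an elliptic conic bundle of degree 8.
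- If $m=5$ and $X$ is minimal of Albanese dimension two, then $q\le3$.

### New results

**Theorem A.** *Let $E\subset\mathbb P^4$ be an elliptic normal quintic curve. Let $n\equiv\pm1\pmod 5$, with $n\ge4$ or $n\le-6$, and put $a=(n^2-1)/5$. The secant variety of $E$ contains a smooth minimal surface of general type $X_n$ with*
$$q=1,\qquad d=n^2+n+3,\qquad HK=a(n^2+2n+2)-5,$$
$$\chi(\mathcal O)=\tfrac16(n-1)(n+4)(a^2-1),\qquad K^2=6\chi(\mathcal O)-(n-1)(2n+3).$$
*One has $m(X_n)=5$, and $X_n$ is not the pull-back of a surface by a finite self-map of $\mathbb P^4$ of degree greater than one.*

The first cases are as follows.

| $n$ | $d$ | $\pi$ | $p_g$ | $K^2$ |
|---|---|---|---|---|
| 4 | 23 | 49 | 32 | 159 |
| −6 | 33 | 106 | 112 | 609 |
| 6 | 45 | 196 | 400 | 2325 |

The next two theorems make no assumption on the singularities of the hypersurface, on minimality, or on the Albanese dimension.

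**Theorem B.** *Let $X\subset\mathbb P^4$ be a smooth surface.*

1. *If $m\le4$ and $q>0$, then $X$ is an elliptic quintic scroll or an elliptic conic bundle of degree 8.*
2. *If $m=5$ and $X$ is of general type, then $q\le1$.*

**Theorem C.** *For every $m$, the irregularity of smooth surfaces $X\subset\mathbb P^4$ with $m(X)=m$ is bounded. More precisely, there is a constant $d_0(m)$ such that $q\le\binom{m-1}2$ whenever $d>d_0(m)$.*

Thus all but finitely many families of smooth surfaces on quintics have $q\le1$, and infinitely many have $q=1$. The hypothetical surfaces with $q=3$ described in [NR, §10] do not exist. I do not settle the conjecture $q\le2$ in general, nor for the finitely many families on quintics that are not of general type.

Theorem A uses the abelian surface $E\times E$ that is contracted onto $E$ by the resolution of the secant variety. We find divisors meeting it exactly in the graph of multiplication by $n$, and these stay smooth under the contraction. For Theorems B and C, we show that the irregularity of $X$ usually comes from a resolution of the hypersurface.

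We write KV for the Kawamata–Viehweg vanishing theorem, and "free" for base point free.

## 2. Proof of Theorem A

### 2.1. The secant bundle

This model is classical; compare [ADHPR]. Choose an origin $o\in E$ with $\mathcal O_E(1)=\mathcal O_E(5o)$. Put $A=E\times E$, with coordinates $(x,y)$, and let $\tau:A\to T=\operatorname{Sym}^2E$ be the quotient. Define
$$Y=\{(\xi,p)\in T\times\mathbb P^4:\ p\in\langle\xi\rangle\}.$$
Then $Y\to T$ is a $\mathbb P^1$-bundle, so $q(Y)=q(T)=1$. The second projection $\psi$ maps $Y$ onto the secant variety $V$. We embed $A$ in $Y$ by $(x,y)\mapsto(\tau(x,y),x)$.

**Lemma 2.1.** *We have $\psi^{-1}(E)=A$ as sets, and $\psi$ is an injective immersion on $Y\setminus A$. At a point $(x,y)\in A$, the kernel of $d\psi$ is the tangent line to $\{x\}\times E$.*

*Proof.* Every subscheme of $E$ of length at most four is linearly independent. So there are no trisecant lines, and distinct secant or tangent lines can meet only on $E$. This gives the set-theoretic statements.

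Let $v$ be a local lift of $E$ to $\mathbb C^5$. Over $x\ne y$, the map $\psi$ is given by $[v(x)+t\,v(y)]$. The vectors $v(x),v'(x),v(y),v'(y)$ are independent. Hence $d\psi$ has rank three for $t\neq0$ and rank two for $t=0$.

Near the diagonal, write $x=s+t$ and $y=s-t$. Then $s,t^2$ are coordinates on $T$, and the secant line has basis
$$\frac{v(x)+v(y)}2=v(s)+\frac{t^2}2v''(s)+\cdots,\qquad \frac{v(x)-v(y)}{2t}=v'(s)+\frac{t^2}6v'''(s)+\cdots.$$
At $t=0$ and the point $[\alpha v+\beta v']$, the image of the differential of the map of affine cones is spanned by
$$v,\quad v',\quad \beta v'',\quad \alpha v''/2+\beta v'''/6.$$
So $d\psi$ has rank three if $\beta\ne0$, and rank two if $\beta=0$, which is the point of $A$.

Thus the kernel along $A$ is always a line. It is the stated one because $\psi$ contracts $\{x\}\times E$. ∎

**Corollary 2.2.** *If a smooth surface $X\subset Y$ meets $A$ scheme-theoretically in $\Gamma_n=\{y=nx\}$, then $\psi|_X$ is an embedding.*

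*Proof.* The curve $\Gamma_n$ maps isomorphically to $E$, so $\psi|_X$ is injective. At $p\in\Gamma_n$, the line $T_pX\cap T_pA=T_p\Gamma_n$ differs from $\ker d\psi\subset T_pA$. So $\psi|_X$ is an immersion. ∎

### 2.2. Divisor classes

For a homomorphism $\lambda=ix+jy:A\to E$, write $\lambda^2$ for $\lambda^*\mathcal O_E(o)\in\operatorname{Pic}A$. By the theorem of the cube and the symmetry of $\mathcal O_E(o)$, linear identities among squares of integral linear forms hold in $\operatorname{Pic}A$. A class $\alpha x^2+2\beta xy+\gamma y^2$ is ample if the form is positive definite. Its degree on $\Gamma_n$ is $\alpha+2\beta n+\gamma n^2$.

On $T$, let $C=\tau(\{o\}\times E)$, and let $f$ be the fibre over $o$ of the sum map $T\to E$. Then
$$\tau^*C=x^2+y^2,\qquad \tau^*f=(x+y)^2,\qquad C^2=Cf=1,\qquad f^2=0.$$

The map $\tau^*$ is injective on Picard groups. Indeed, $\tau_*\mathcal O_A=\mathcal O_T\oplus\delta^{-1}$, where $\delta^2$ is the class of the nonempty branch curve. If $\tau^*\eta$ is trivial, then $\eta$ is numerically trivial and $\eta\oplus(\eta\otimes\delta^{-1})$ has a section. This forces $\eta$ to be trivial.

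We have $Y=\mathbb P(\mathcal E)$, where $\mathcal E=\tau_*\mathcal O_A(5x^2)$, with tautological class $H$ and $H|_A=5x^2$. Since $\tau$ is ramified along the diagonal,
$$\tau^*K_T=-(x-y)^2,\qquad \tau^*\det\mathcal E=5x^2+5y^2-(x-y)^2.$$
Hence $K_T=-2C+f$ and $\det\mathcal E=3C+f$, so $K_Y=-2H+C+2f$. The class $K_Y+A$ comes from $T$ and is trivial on $A$ by adjunction. Therefore
$$A\sim-K_Y=2H-C-2f,\qquad A|_A=7x^2-4xy-3y^2. \tag{1}$$

On $Y$ we have $HC^2=HCf=1$ and $Hf^2=0$. Computing on $A$ gives $AHC=AHf=5$ and $AH^2=0$. By (1),
$$H^2C=4,\qquad H^2f=3,\qquad H^3=5.$$
In particular, $V$ is a quintic.

Now set
$$M=aH+(n+1)C-nf.$$
Because $5a=n^2-1$, we obtain the key identity
$$M|_A=(n^2-1)x^2+(n+1)(x^2+y^2)-n(x+y)^2=(y-nx)^2=\mathcal O_A(\Gamma_n). \tag{2}$$
The intersection numbers above give
$$\begin{aligned}
MH^2&=n^2+n+3,& M^2H&=a(n^2+2n+2),& M^3&=a^2(n-1)(n+4),\\
MAH&=5,& M^2A&=0,& MA^2&=-(n-1)(3n+7).
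\end{aligned}\tag{3}$$

### 2.3. Positivity

**Lemma 2.3.** *The class $M-uA$ is free for some integer $u\ge1$.*

*Proof.* The classes $H$, $jC$ and $jf$ are free for $j\geq2$; for the last two, use the free system $|jo|$ on $E$. The class $4C-2f$ is also free. It is the pull-back of $\mathcal O(1)$ by the morphism $T\to\mathbb P^1$ given by $\wp(x-y)$.

We claim that $G_j=H-C+jf$ is free for $j\ge3$. Let $Y_t$ be a fibre of $Y\to E$, lying over the fibre $f_t\cong\mathbb P^1$ of $T\to E$. The bundle $\mathcal E|_{f_t}$ is the direct image of a line bundle of degree five under a double cover $E\to\mathbb P^1$. Thus $H^1(\mathcal E|_{f_t}(-2))=0$, so $\mathcal E|_{f_t}(-1)$ is globally generated and $G_j|_{Y_t}$ is free. By the projection formula, $H^1(Y,G_j-Y_t)$ is the first cohomology group of a line bundle on $A$ of numerical class
$$4x^2-y^2+(j-1)(x+y)^2.$$
This form is positive definite for $j\geq3$, so the group vanishes. The claim follows.

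Now
$$M-uA=(a-2u)H+(n+1+u)C+(2u-n)f,$$
and the following choices make it a sum of free classes.

| $n$ | $u$ | $M-uA$ |
|---|---|---|
| $4$ | $1$ | $H+2C+(4C-2f)$ |
| even, $\ge6$ | $n/2$ | $(a-n)H+(n+1+u)C$ |
| odd, $\ge9$ | $(n+3)/2$ | $(a-n-3)H+(n+1+u)C+3f$ |
| $-6$ | $2$ | $2G_3+G_4$ |
| $\le-9$ | $-n-1$ | $\frac15(n+1)(n+9)H+(-3n-2)f$ |

This covers every $n$ in Theorem A. ∎

**Lemma 2.4.** *The class $M$ is nef and big, and $M-A$ is nef.*

*Proof.* By Lemma 2.3, both classes are nonnegative on curves not contained in $A$. The restriction $M|_A$ is nef by (2). Moreover,
$$(M-A)|_A=(n^2-7)x^2+2(2-n)xy+4y^2$$
has determinant $(3n-8)(n+4)>0$, so it is ample. Finally, $M^3>0$ by (3). ∎

### 2.4. The surfaces

By (1) and KV,
$$H^1(Y,M-A)=H^1(Y,K_Y+M)=0.$$
So $H^0(Y,M)$ surjects onto $H^0(A,\mathcal O_A(\Gamma_n))$, which is one-dimensional. A general $X_n\in|M|$ therefore meets $A$ scheme-theoretically in the smooth curve $\Gamma_n$. In particular, $X_n$ is smooth along $X_n\cap A$.

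By Lemma 2.3, the base locus of $|M|$ lies in $A$. Bertini's theorem shows that $X_n$ is smooth everywhere, and Corollary 2.2 embeds it in $V\subset\mathbb P^4$.

KV gives $H^1(Y,-M)=H^2(Y,-M)=0$. Hence $X_n$ is connected and $q(X_n)=q(Y)=1$. Its canonical class $(M-A)|_{X_n}$ is nef. Formula (3) gives the stated values of $d$ and $HK$, and also
$$K^2=(n-1)\bigl(a^2(n+4)-3n-7\bigr)>0.$$
So $X_n$ is minimal of general type. The value of $\chi$ follows from the double point formula
$$d^2-10d-5HK-2K^2+12\chi=0.$$

Since $d\ge23$ and $X_n$ lies on the irreducible quintic $V$, Bézout's theorem gives $m(X_n)=5$.

Finally, suppose that $X_n$ is the pull-back of $X'$ by a finite map given by forms of degree $e\geq2$. The polynomial ring is free over the subring generated by these forms. So the homogeneous ideal of $X_n$ is extended from that of $X'$, and $5=e\cdot m(X')$. Thus $X'$ lies in a hyperplane. Then $X'$ and $X_n$ are complete intersections, contradicting $q(X_n)=1$. ∎

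## 3. Irregularity comes from the hypersurface

We now reset the notation. Let $X\subset\mathbb P^4$ be a smooth surface with $m=m(X)\geq2$, and let $V\supset X$ be a hypersurface of degree $m$. It is integral by minimality of $m$. Put
$$L=K_X+(5-m)H.$$
The next proof moves $X$ in a pencil on $V$, as in Hartshorne's theory of generalized divisors [Ha].

**Proposition 3.1.** *Suppose that $L$ is big and has a nonzero section. Then $V$ has a projective resolution $Y$ containing $X$ as a smooth fibre of a morphism $Y\to\mathbb P^1$, and the restriction*
$$H^1(Y,\mathbb Q)\longrightarrow H^1(X,\mathbb Q)$$
*is an isomorphism.*

*Proof.* Let $I\subset\mathcal O_V$ be the ideal of $X$. Since $\omega_V=\mathcal O_V(m-5)$, duality gives
$$0\to\mathcal O_V\to\mathcal Hom(I,\mathcal O_V)\to\mathcal O_X(L)\to0.$$
Choose a nonzero section $\sigma$ of $L$, with divisor $D$. As $H^1(\mathcal O_V)=0$, it lifts to a map $\varphi:I\to\mathcal O_V$. This map is multiplication by a nonconstant rational function.

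For each $\lambda\in\mathbb A^1$, the map $1-\lambda\varphi:I\to\mathcal O_V$ is injective. The cokernels therefore define a flat family $\mathcal X\subset V\times\mathbb A^1$ with $X_0=X$. Over a Zariski neighbourhood $U$ of $0$, the family is smooth with connected fibres. The threefold $\mathcal X_U$ is birational to $V$, because over $V\setminus X$ its equation is $\lambda\varphi=1$. Let $Y$ be a smooth projective compactification of $\mathcal X_U$ on which the maps to $V$ and $\mathbb P^1$ are regular.

Every $X_\lambda$ contains the support of $D$. Indeed, the map $\mathcal Hom(I,\mathcal O_V)\to\mathcal Hom(I,\mathcal O_X)$ kills $\mathcal O_V$, so it factors through $\mathcal O_X(L)$. If $\sigma(p)=0$, it follows that $\varphi(I)\subset\mathfrak m_p$, and hence $p\in X_\lambda$.

Let $\widetilde D$ be the disjoint union of the normalized components of $D$. Their Jacobians generate $\operatorname{Alb}X$. Otherwise, some nonconstant map from $X$ to an abelian variety would contract every component of $D$. This would give a nonzero nef class orthogonal to the big divisor $D$, which is impossible. So $H^1(X,\mathbb Q)\to H^1(\widetilde D,\mathbb Q)$ is injective.

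The morphism $\widetilde D\times U\to\mathcal X_U$ now embeds the local system $H^1(X_\lambda,\mathbb Q)$ in a constant one. Its monodromy is therefore trivial. By Deligne's global invariant cycle theorem [De, 4.1.1], the monodromy invariants are the image of $H^1(Y,\mathbb Q)$. This proves surjectivity.

For injectivity, consider the map from $Y$ to the quotient of $\operatorname{Alb}Y$ by the image of $\operatorname{Alb}X$. It contracts one fibre of $Y\to\mathbb P^1$, hence all fibres. It factors through $\mathbb P^1$, so the quotient is zero. ∎

Let $S\subset\mathbb P^3$ be a general hyperplane section of $V$, and $\widetilde S$ the minimal resolution of its normalization. Let $g$ be the geometric genus of a general plane section of $S$. Applying KV on $Y$ and on $\widetilde S$ gives
$$q(Y)=q(\widetilde S)\le g\le\binom{m-1}2,\qquad h^2(\mathcal O_Y)\le p_g(\widetilde S). \tag{4}$$

**Proof of Theorem C.** The cases $m\le4$ follow from Theorem B(1), proved independently below. Assume $m\ge5$.

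If $K_X-(m-4)H$ is effective, then $L$ is big and effective. Proposition 3.1 and (4) give $q\le\binom{m-1}2$.

Otherwise, restrict $K_X-jH$ to a smooth hyperplane section for $0\le j\le m-5$. Each restriction has at most $\pi$ independent sections. Hence
$$\chi(\mathcal O_X)\le1+p_g\le1+(m-4)\pi\le1+(m-4)d^2/2.$$
On the other hand, for $d\ge(m-1)^2+2$ one has $\chi(\mathcal O_X)\ge P_m(d)$, where $P_m$ is a cubic polynomial depending only on $m$, with positive leading coefficient. This is due to Ellingsrud–Peskine and Decker–Schreyer [EP, DS]; see [NR, §1]. Thus $d\le d_0(m)$ for some constant $d_0(m)$, and then $q\le\pi\le d_0(m)^2/2$. ∎

## 4. Quartics and quintics

**Proposition 4.1.** *If $m\in\{4,5\}$ and $L$ is big and effective, then $q(X)\le m-4$.*

**Proof of Theorem B from Proposition 4.1.** An irregular surface of general type has $p_g\geq q>0$. For $m=5$ we have $L=K_X$, so part (2) follows.

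For part (1), the case $m\leq3$ was recalled in §1. Let $m=4$ and $q>0$, so that $L=K_X+H$. By adjunction theory [SV], on an irregular surface this class is free and big unless $X$ is a scroll or a conic bundle. Proposition 4.1 leaves only these two cases.

The only irregular scroll in ℙ⁴ is the elliptic quintic scroll (Lanteri; see [NR, §7]). An irregular conic bundle in ℙ⁴ is elliptic of degree 8 (Ellia–Sacchiero and Braun–Ranestad, in the corrected form [ADS, Theorem 0.2]). ∎

It remains to prove Proposition 4.1. Suppose that $q\ge m-3$. By §3,
$$q=q(Y)=q(\widetilde S),\qquad HK_{\widetilde S}=2g-2-m.$$

### Step 1. The surface $\widetilde S$ is birationally ruled

Suppose that it is not.

If $m=4$, then $HK_{\widetilde S}\ge0$ forces $g=3$, so $S$ is normal. The divisor $-K_{\widetilde S}$ is then effective and exceptional. It must be zero, since $\widetilde S$ is not ruled. So $S$ has only Du Val singularities and $q=0$, a contradiction.

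Let $m=5$. Since $\chi(\mathcal O_{\widetilde S})\ge0$, we have $p_g(\widetilde S)\ge q-1\geq1$. Let $J\subset\mathcal O_{\mathbb P^3}$ be the adjoint ideal: it contains $I_S$, and $(J/I_S)(1)$ is the direct image of $\omega_{\widetilde S}$. Its zero locus lies in $\operatorname{Sing}S$ and contains the non-normal locus. Grauert–Riemenschneider vanishing and KV give
$$h^0(J(1))=p_g(\widetilde S),\qquad h^1(J(1))=q,\qquad h^1(J(2))=0.$$
So $J$ defines a subscheme of a plane. Its ideal in that plane has the form $I_R(-\delta)$, where $R$ is finite and $\delta$ is the degree of the curve part. We have $h^1(J(k))=h^1(I_R(k-\delta))$.

- If $\delta\ge2$, then $h^1(J(2))=0$ forces $R$ to have length at most one. Thus $q\le1$.
- If $\delta=1$, then $S$ is singular along a line. The planes through it cut a pencil of residual curves of degree at most three. As $S$ is not ruled, this is a genus one pencil over $\mathbb P^1$. Thus $q\le1$.
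- If $\delta=0$ and $p_g(\widetilde S)\ge2$, then $R$ lies on a line. Its length is at most three, because $h^1(J(2))=0$. Again $q\le1$.

Consequently $S$ and $V$ are normal, $p_g(\widetilde S)=1$ and $q=2$.

Let $\eta$ be the wedge product of two independent holomorphic 1-forms on $Y$. If $\eta=0$, then $\widetilde S$ fibres over a curve of genus two. The general fibre has positive genus, hence degree at least three. The relative canonical class is pseudoeffective, so $5=HK_{\widetilde S}\geq2\cdot3$, which is absurd.

Hence $\eta\neq0$, and $h^2(\mathcal O_Y)=1$ by (4). Also $h^3(\mathcal O_Y)=0$, since otherwise adjunction would give $p_g(\widetilde S)\ge4$. Therefore
$$\chi(K_Y+H)=\chi(K_Y)+\chi(K_{\widetilde S})=0.$$
By KV, $K_Y+H+P$ has no cohomology at all for any $P\in\operatorname{Pic}^0Y$. Let $\alpha$ be the Albanese map of $Y$. The Fourier–Mukai transform is an equivalence [Mu], so $R\alpha_*\mathcal O_Y(K_Y+H)=0$. Each component $\ell$ of a general fibre of $\alpha$ thus satisfies $h^0(K_\ell+H)=0$. By Riemann–Roch, it is a line.

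Since $\omega_V$ is trivial, $\eta$ defines a vector field on $V_{\rm reg}$ tangent to these lines. By normality and the Euler sequence, this field is induced by a nonscalar endomorphism $v$ of $\mathbb C^5$. The vectors $x,vx,v^2x$ are dependent for $[x]\in V$. This condition is given by cubics, so it holds on all of $\mathbb C^5$. Thus $v$ has quadratic minimal polynomial. After adding a scalar and rescaling, there are three cases.

*(i) $v$ has rank one.* Then $V$ is a cone over $S$, with some vertex $p$. Let $\widehat X$ be $X$, blown up at $p$ if $p\in X$. Projection from $p$ gives a surjection $\widehat X\to S$ that contracts only lines. Its composite with the rational map $S\dashrightarrow\operatorname{Alb}\widetilde S$ is a morphism, and contracts those lines too. So the graph of this rational map is finite over $S$. As $S$ is normal, the map is regular. This is impossible, because $q=2$ while $H^1(S,\mathbb Q)=0$ by the Lefschetz theorem.

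*(ii) $v=x_3\partial_3+x_4\partial_4$.* The equation of $V$ is homogeneous in $x_3,x_4$, of degree at most one because $V$ is not singular along a plane. So $V$ is birational to the product of a curve and $\mathbb P^2$. This contradicts $\eta\ne0$.

*(iii) $v=x_0\partial_3+x_1\partial_4$.* The equation of $V$ is killed by $v$. In the chart $x_0=1$, with $z=x_4-x_1x_3$, it has the form
$$f_1z^2+f_3z+f_5=0,\qquad f_i\in\mathbb C[x_1,x_2],\quad \deg f_i\le i.$$
So $V$ is birational to $W\times\mathbb A^1$, where $W$ is birationally ruled or is a double plane with branch curve of degree at most six. Such a double plane is birationally ruled or K3. This contradicts $h^1(\mathcal O_Y)=2$ and $h^2(\mathcal O_Y)=1$.

### Step 2. The Albanese fibres

By Step 1 and (4), $h^2(\mathcal O_Y)=0$. So the Albanese map of $Y$ is a fibration onto a curve $B$ of genus $q$. By Proposition 3.1, its restriction to $X$ is nonconstant. Let $F$ be a component of a general fibre of $X\to B$. Since $L$ is big,
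$$0<LF=2g(F)-2+(5-m)\deg F. \tag{5}$$
In particular, $F$ is neither a line nor a conic.

Let $V_t\subset V$ be the image of a general fibre of $Y\to B$, and put $e=\deg V_t$. By Bertini's theorem, its general hyperplane section is a single fibre of the ruling of $\widetilde S$.

**Claim.** *If $e\geq2$, then $V$ is normal, and $V_t$ is an irreducible quadric surface or a cubic surface spanning $\mathbb P^4$. If also $m=4$, then $S$ has at most two non-rational singular points.*

Every $(-1)$-curve on $\widetilde S$ has positive degree. A reducible fibre of the ruling contains two $(-1)$-curves, or one of multiplicity at least two. We can therefore contract to a $\mathbb P^1$-bundle through curves of successive degrees $\mu_i$ with $1\le\mu_i\le e/2$. (The direct image of $H$ stays nef, and positive on $(-1)$-curves.) On the $\mathbb P^1$-bundle, $2H+eK$ is numerically a multiple of a fibre, so its square is zero. Pulling back gives
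$$e(2g-2-m)+m=2e^2(q-1)+\sum_i\mu_i(e-\mu_i). \tag{6}$$

Assume $e\ge2$. Then (6) excludes $g\le\binom{m-1}2-2$.

If $g=\binom{m-1}2-1$, then $S$ is singular along a line. The residual curves in the planes through it have degree at most $m-2$. Their components have genus less than $q$, so they lie in fibres over $B$. Projection from the line therefore factors through a map $B\to\mathbb P^1$ of degree at least two. This gives $2e\le m-2$, a contradiction. Hence $g=\binom{m-1}2$, and $S$ and $V$ are normal.

For $m=5$, equation (6) now gives $5e+5\ge2e^2$, so $e\le3$.

For $m=4$, it gives $q=1$ and $\sum\mu_i(e-\mu_i)=4$. The geometric genera of the singular points of $S$ sum to
$$\chi(\mathcal O_S)-\chi(\mathcal O_{\widetilde S})=2.$$
So there are at most two non-rational points. Suppose that $e\ge4$. Then there is exactly one $\mu_i$, and $K_{\widetilde S}^2=-1$. The effective exceptional divisor $\Delta=-K_{\widetilde S}$ is supported exactly over the non-rational points, so there is just one such point. Let $Z$ be its fundamental cycle. Since $\Delta$ is nonpositive on exceptional curves, we have $\Delta\ge Z$ and
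$$-1=\Delta^2\le\Delta Z\le Z^2\le-1.$$
Thus $\Delta=Z$. By Laufer [La], the singularity is then minimally elliptic and has geometric genus one, not two. So $e\le3$ in this case too.

Finally, suppose that $e=3$ and $V_t$ lies in a hyperplane. The general fibres on $S$ are then plane cubics. The residual curves in their planes have degree at most two, so they consist of components of the finitely many special fibres. These planes must therefore contain a fixed line. Projection from this line factors through $B$, giving $2e\le m-1$, which is false. The claim is proved.

### Step 3. The case $e\ge2$ is impossible

By the claim, $V_t$ is a quadric, a smooth cubic scroll, or the cone over a twisted cubic. It is normal and ℚ-factorial. Its anticanonical class is respectively $2H$, $2H-r$ (with $r$ a ruling), or $\frac53H$. In each case
$$N=-K_{V_t}-(5-m)H$$
is positive on every irreducible curve that is not a line. Thus $NF>0$.

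The map to $B$ is regular on $V_{\rm reg}$, with smooth general fibre. By adjunction, $N$ is trivial on $V_t\cap V_{\rm reg}$. Hence $N$ is linearly equivalent to a divisor supported on curves of $\operatorname{Sing}V$. There are finitely many such curves. So one of them, say $\Gamma$, lies on every general $V_t$ and meets the general fibre of $X\to B$.

The fibres of $X\to B$ are pairwise disjoint in $\mathbb P^4$. It follows that $\Gamma\subset X$ and that $\Gamma$ dominates $B$. In particular, its geometric genus is at least $q$.

If $m=4$, then $\deg\Gamma\geq3$. Every point of $\Gamma\cap S$ lies on all general fibres of $S\dashrightarrow B$, so it is a non-rational singularity. This contradicts the claim.

If $m=5$, then $\Gamma$ has genus at least two, so it cannot lie on two distinct irreducible quadric surfaces. Hence the $V_t$ are cubics, and $\Gamma$ spans $\mathbb P^4$. Another general member $V_{t'}$ is cut out by quadrics, so some quadric $Q$ contains $\Gamma$ but not $V_t$. By Castelnuovo's bound, $\Gamma=V_t\cap Q$ is a smooth sextic of genus two. The rulings of $V_t$ cut out its unique $g^1_2$. Thus $\Gamma$ determines $V_t$, which is absurd.

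### Step 4. The case $e=1$ is impossible

The planes $V_t$ form a $\mathbb P^2$-bundle $Y'\subset B\times\mathbb P^4$, birational to $V$. Let $\mathcal Q$ be the corresponding rank two quotient of $\mathbb C^5\otimes\mathcal O_B$; it has degree $m$. The graph of $X\to B$ embeds $X$ in $Y'$. Write $X\equiv kH+bf$, where $f$ is now the fibre class of $Y'\to B$. Then $k\ge1$ is the degree of the fibres of $X\to B$, and $d=mk+b$.

*The planes have no common line $\Lambda$.* Otherwise $X\cap(B\times\Lambda)$ would surject onto $B$ and embed in $\Lambda\cong\mathbb P^1$.

So the rulings of $S$ are neither concurrent nor coplanar. They form a curve of degree $m$ in the quadric $\operatorname{Gr}(1,\mathbb P^3)\subset\mathbb P^5$, birational to $B$. This curve is not planar, since its plane would be contained in the quadric. Castelnuovo's bound gives $q\le m-3$. Hence $q=m-3$ and $h^0(\det\mathcal Q)=4$.

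*The planes have a common point.* Otherwise $\mathbb C^5\to H^0(\mathcal Q)$ is injective. A general section gives an extension
$$0\to\mathcal O_B\to\mathcal Q\to\det\mathcal Q\to0,$$
and all four sections of $\det\mathcal Q$ must lift. The multiplication map
$$H^0(\det\mathcal Q)\otimes H^0(K_B)\to H^0(K_B\otimes\det\mathcal Q)$$
is surjective. This is trivial for $q=1$, and follows from the base point free pencil trick for $q=2$. By Serre duality, the extension splits. So $\mathcal Q$ has a trivial quotient and all the planes lie in a hyperplane, a contradiction.

Let $p$ be the common point. Since $X$ embeds in $\mathbb P^4$,
$$b=X\cdot(B\times\{p\})\in\{0,1\}.$$

The normal bundle of $Y'$ in $B\times\mathbb P^4$ is $\mathcal Q(H)$. With $w=2q-2$, we obtain
$$c(N_{X/\mathbb P^4})=(1+X)\bigl(1+(2H+mf)+(H^2+mHf)\bigr)(1+wf)\big|_X.$$
The self-intersection formula $c_2(N_{X/\mathbb P^4})=d^2$ becomes
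$$(mk+b)^2=2(mk^2+2kb)+(m+w)k^2+(mk+b)+(m+2w)k.$$
For $(m,w)=(4,0)$ it gives $k=2-b$. For $(m,w)=(5,2)$ it gives $8k=14-6b$. In both cases $k\le2$, so $F$ is a line or a conic. This contradicts (5), and completes the proof of Proposition 4.1. ∎
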